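# Measuring Independence of Datasets without the Curse of Dimensionality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stream of $m$ tuples from $[n]^k$ defines a joint distribution and $k$ marginals. Braverman and Ostrovsky showed that the statistical distance between the joint distribution and the product of the marginals can be $(1\pm\varepsilon)$-approximated in one pass, in space doubly exponential in $k$. The best bound since, due to Li, Woodruff and Yasuda, is $2^{O(k^2)}(\varepsilon^{-1}k\log n)^{O(k)}$. We give a one-pass algorithm whose space and time are polynomial in $k$, $1/\varepsilon$ and $\log(nm)$. It supports deletions. More generally, the entrywise $\ell_1$ distance between any tensor and a rank-one tensor can be estimated from polynomial-size linear sketches of the tensor and of the separate factors.

## 1. Introduction

Let $k,n,m\ge2$. A stream of at most $m$ insertions and deletions of tuples from $[n]^k$ leaves a nonempty multiset. Let $P$ be its empirical distribution, with marginals $P_1,\dots,P_k$. The *independence problem* is to estimate
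$$\Delta=\tfrac12\|P-P_1\otimes\cdots\otimes P_k\|.$$
Throughout, $\|\cdot\|$ denotes the entrywise $\ell_1$ norm of a vector, matrix or tensor. The known one-pass bounds, for constant failure probability, are as follows.

| Source | Range | Approximation | Space |
|---|---|---|---|
| Indyk, McGregor [IM08] | $k=2$ | $O(\log n)$ | polylogarithmic |
| Braverman, Ostrovsky [BO10] | all $k$ | $1\pm\varepsilon$ | $(\varepsilon^{-1}\log nm)^{(30+k)^k}$ |
| Braverman, Roytman, Vorsanger [BRV15] | $k=2$ | $1\pm\varepsilon$ | $O(\varepsilon^{-7}\log^{12}n\,\log^2(nm/\varepsilon))$ |
| Li, Woodruff, Yasuda [LWY21] | all $k$, $m=n^{O(k)}$ | $1\pm\varepsilon$ | $2^{O(k^2)}(\varepsilon^{-1}k\log n)^{O(k)}$ |

For the Euclidean distance, polynomial dependence on $k$ follows from [AKK+20]. As [LWY21] points out, that method fails for $\ell_1$. We obtain polynomial dependence for statistical distance.

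**Theorem 1.** For $\varepsilon,\delta\in(0,1/2)$, there is a one-pass algorithm that returns $(1\pm\varepsilon)\Delta$ with probability at least $1-\delta$ and uses
$$(k/\varepsilon)^{O(1)}\cdot\tilde O(\log^3(nm))\cdot\log(1/\delta)$$
bits, including its random bits. The exponent $O(1)$ is an absolute constant, and $\tilde O$ hides a fixed power of $\log\log(nm)$. The update and reporting times are polynomial in this bound.

For constant $\varepsilon$, earlier bounds are polylogarithmic only when $k$ is constant. Theorem 1 is polylogarithmic for every polylogarithmic $k$. The method also applies to signed tensors.

**Theorem 2.** Let $A\in\mathbb Z^{[n]^k}$ and $x_1,\dots,x_k\in\mathbb Z^n$ have entries of absolute value at most $m$. There are jointly distributed random linear maps $S_0,\dots,S_k$, independent of the input, such that
$$\|A-x_1\otimes\cdots\otimes x_k\|$$
can be $(1\pm\varepsilon)$-approximated from $S_0A,S_1x_1,\dots,S_kx_k$ with probability at least $1-\delta$. The sketch size, seed length, update time and decoding time are $\mathrm{poly}(k,1/\varepsilon,\log(nm),\log(1/\delta))$.

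Our exponents of $k$ and $1/\varepsilon$ are large and have not been optimized. Also, Theorem 2 concerns a single rank-one term, whereas the exponential-size sketch of [LWY21] handles arbitrary sums of such terms.

### The idea

Earlier algorithms nest one sketch per coordinate, so the sizes multiply. We never combine more than three sketches: one for the coordinates before $l$, one for coordinate $l$, and one for the coordinates after $l$. We do not compute a sketch of the product distribution at all.

Instead, the decoder sweeps through the coordinates and solves a learning problem at each. Let $E_l$ be the joint distribution of the first $l$ coordinates minus the product of their marginals. All we need to know about $E_l$ is the function $r\mapsto\|r+E_l\|$, and only at vectors $r$ derived from slices of the data.

Since $\ell_1$ distances are squared Hilbert distances, this function is described by a point of a Hilbert space. We allow *every* point of that space, including those that correspond to no vector. The resulting class of functions has two properties:

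1. It is closed under adding a coordinate.
2. A perceptron can replace any member by a member with a short description, using few sampled slices.

The function learned at step $l$ supplies the training labels for step $l+1$. By closure, each learning problem is exactly realizable, whatever errors were made earlier. The errors of the $k$ steps therefore add rather than multiply.

We use several known ideas. The Hilbert embedding is classical [Sch38]. The learning argument is the perceptron potential argument [Nov62], in the style of weak regularity [FK99]. Lemma 4 is a form of precision sampling [AKO11]. The layout of the measurements, and the construction in Section 6, resemble tensor-train sketches for the Frobenius norm [KVV23]. Coordinate-by-coordinate compression also appears in offline algorithms for statistical distance [FLL24, BCFM26], which have full access to the factors.

## 2. Two sketching tools

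**Fact 3** ([Ind06, KNW10]). For $N\ge1$ and $\tau\in(0,1/2]$, there is a random vector $\zeta\in\mathbb R^N$ with $\mathbb E|\zeta_i|=O(\log(N/\tau))$ such that, for all $r\ne0$ and $t\ge0$,
$$\Big|\Pr\big[|\langle\zeta,r\rangle|\le t\|r\|\big]-\tfrac2\pi\arctan t\Big|\le\tau .$$
Its entries are $O(\log(N/\tau))$-bit fixed-point numbers, efficiently computable from a seed of $\tau^{-O(1)}\log(2N)$ bits.

The entries are truncated and rounded Cauchy variables of bounded independence. Let $C$ have $O(\tau^{-2}\log(1/\rho))$ independent rows of this kind. For each fixed $r$, the median absolute entry of $Cr$ is $(1\pm\tau)\|r\|$ with probability at least $1-\rho$. We call $C$ a *norm sketch*.

The second tool sums a nonlinear function over many vectors, given only a few linear combinations of them. Define
$$\omega(t)=t-1\ \text{ on }[1,2],\qquad \omega(t)=2-t/2\ \text{ on }[2,4],\qquad \omega(t)=0\ \text{ elsewhere}.$$
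Then $0\le\omega\le1$, $\omega$ is $1$-Lipschitz, and $\sum_{s\in\mathbb Z}\omega(2^st)=1$ for all $t>0$.

**Lemma 4 (summation).** Given $N\ge 2$ and $\tau,\rho\in(0,1/2]$, there are a number $\Lambda>0$ and a random $b\times N$ integer matrix $U$, where
$$b=O(\tau^{-4}\log(N/\tau)\log(1/\rho)),$$
with the following property.

Let $v_1,\dots,v_N$ lie in a normed space, with $\sum_i\|v_i\|\le11$. Let $F$ be a real, positively homogeneous, $L$-Lipschitz function on that space. Put $w_j=\sum_iU_{ji}v_i$. With probability at least $1-\rho$, all numbers $f_j,\mu_j$ satisfying $|f_j-F(w_j)|\le\tau L\|w_j\|$ and $\mu_j=(1\pm\tau)\|w_j\|$ obey
$$\Big|\frac1b\sum_{j}f_j\,\omega(\mu_j/\Lambda)-\sum_iF(v_i)\Big|=O(\tau L).\tag{1}$$
Each entry of $U$, and the seed of each row, has $O(\log(N/\tau))$ bits.

*Proof.* Assume $L=1$. Let $J$ be the least positive integer with $2^J\ge22NJ/\tau^3$, and set $\Lambda=11J/\tau^2$. Thus $J=O(\log(N/\tau))$.

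The rows of $U$ are independent copies of a vector $\xi$ with pairwise independent entries. Each entry equals $2^s$ with probability $2^{-s}$ for $1\le s\le J$, and equals $0$ otherwise. To generate $\xi_i$, take the position of the first nonzero bit of a pairwise independent $J$-bit hash of $i$. For all $t>0$,
$$\mathbb E\xi_i=J,\qquad \Pr[\xi_i>t]\le2/t,\qquad \mathbb E[\xi_i^2\mathbf 1_{\xi_i\le t}]\le2t.$$

*Tails.* Put $w=\sum_i\xi_iv_i$, $a_i=\xi_i\|v_i\|$ and $Y_t=\sum_ia_i\mathbf 1_{a_i\le t}$. Then $\mathbb E\sum_ia_i\le\tau^2\Lambda\le\Lambda/4$ and $\operatorname{Var}Y_t\le22t$. Hence
$$\sum_i\Pr[a_i>t]\le22/t,\qquad \Pr[Y_t\ge\Lambda/2]=O(t/\Lambda^2).\tag{2}$$
Taking $t=\Lambda$ gives
$$\Pr[\|w\|\ge\Lambda/2]=O(1/\Lambda).\tag{3}$$

*Bias.* Let $G(v)=F(v)\,\omega(\|v\|/\Lambda)$. This function is $5$-Lipschitz, vanishes when $\|v\|\le\Lambda$, and satisfies $|G(v)|\le\min(\|v\|,4\Lambda)$. We have
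$$\mathbb E\,G(\xi_iv_i)=F(v_i)\sum_{s=1}^J\omega(2^s\|v_i\|/\Lambda).$$
The last sum lies in $[0,1]$, and it equals $1$ if $\|v_i\|\ge2\Lambda/2^J$. So $\sum_i\mathbb E\,G(\xi_iv_i)$ is within $2N\Lambda/2^J\le\tau$ of $\sum_iF(v_i)$.

Next, pointwise,
$$\Big|G(w)-\sum_iG(\xi_iv_i)\Big|\le6\sum_i\mathbf 1_{a_i>\tau\Lambda}\sum_{i'\ne i}a_{i'}+4\Lambda\,\mathbf 1_{Y_{\tau\Lambda}\ge\Lambda/2}.$$
Indeed, if some $a_i>\tau\Lambda$, compare $G(w)$ with $G(\xi_iv_i)$ and bound each other term by $a_{i'}$. Otherwise every $G(\xi_iv_i)$ vanishes and $\|w\|\le Y_{\tau\Lambda}$. By pairwise independence and (2), the right side has expectation $O(\tau)$. Therefore $\mathbb E\,G(w)=\sum_iF(v_i)\pm O(\tau)$.

*Concentration.* By (3), $\mathbb E\,G(w)^2=O(\Lambda)$. Take $b=\Theta(\Lambda\tau^{-2}\log(1/\rho))$ with a large enough constant. By the Bernstein and Chernoff inequalities, with probability at least $1-\rho$ both of the following hold:

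- the average of the $G(w_j)$ is within $\tau$ of its mean;
- only $O(b/\Lambda)$ indices have $\|w_j\|\ge\Lambda/2$.

Finally, $f_j\omega(\mu_j/\Lambda)$ and $G(w_j)$ both vanish unless $\Lambda/2\le\|w_j\|\le8\Lambda$, and in that case they differ by $O(\tau\Lambda)$. This proves (1). ∎

## 3. Virtual distances

Let $I$ be a finite set. An *embedding* is a map $\Phi$ from $\mathbb R^I$ to a real Hilbert space, with norm $|\cdot|$, such that
$$|\Phi(r)-\Phi(r')|^2=\|r-r'\|.$$
Embeddings exist: send each coordinate $r_i$ to $\operatorname{sign}(r_i)$ times the indicator of the interval between $0$ and $r_i$, viewed in $L_2(\mathbb R)$.

A *virtual distance of radius $B$* is a function of the form
$$h(r)=|\Phi(r)-\psi|^2+\text{constant},$$
where $\Phi$ is some embedding and $|\psi-\Phi(0)|\le B$. The constant may be negative. For example, $r\mapsto\|r+a\|$ is a virtual distance of radius $\sqrt{\|a\|}$.

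Give $\mathbb R^I\times\mathbb R$ the norm $\|(r,\alpha)\|=\|r\|+|\alpha|$. Define the *homogenization* of $h$ by
$$\hat h(r,\alpha)=|\alpha|\,h(r/\alpha)\quad(\alpha\ne0),\qquad \hat h(r,0)=\|r\|.$$
It satisfies $\hat h(tv)=|t|\hat h(v)$ for all real $t$.

By translating, we may assume $\Phi(0)=0$. Put $\Psi(r,\alpha)=|\alpha|\Phi(r/\alpha)$ for $\alpha\neq0$, and $\Psi(r,0)=0$. Expanding the square gives
$$\hat h(r,\alpha)=\|r\|+h(0)|\alpha|-2\langle\Psi(r,\alpha),\psi\rangle.\tag{4}$$
For $v=(r,\alpha)$ and $v'=(r',\alpha')$, polarization gives
$$\langle\Psi(v),\Psi(v')\rangle=K(v,v'):=\tfrac12\big(|\alpha'|\,\|r\|+|\alpha|\,\|r'\|-\|\alpha'r-\alpha r'\|\big).\tag{5}$$

The kernel $K$ does not depend on the embedding. Three properties follow directly from (5):

- $|\Psi(v)|^2=|\alpha|\,\|r\|$.
- $K(\cdot,v')$ is $\|v'\|$-Lipschitz.
- Replacing the three norms in (5) by $(1\pm\tau)$-estimates changes $K(v,v')$ by at most $\tau\|v\|\,\|v'\|$.

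For a matrix $r\in\mathbb R^{I\times[n]}$, write $r_z$ for column $z$.

**Lemma 5 (closure).** Let $h$ be a virtual distance of radius $B$ on $\mathbb R^I$. Let $D\in\mathbb R^{I\times[n]}$ and $x\in\mathbb R^n$ satisfy $\|D\|\le2$ and $\|x\|\le1$. Then
$$g(r)=\sum_{z\in[n]}\hat h\big(r_z+D_z,\ x(z)\big)$$
is a virtual distance of radius $B+2$ on $\mathbb R^{I\times[n]}$, and $|g(0)|\le|h(0)|+3B+2$. Moreover, for $v=(r,\alpha)$,
$$\hat g(v)=\sum_z\hat h(v_z),\qquad\text{where } v_z=(r_z+\alpha D_z,\ \alpha x(z)),\tag{6}$$
and $\sum_z\|v_z\|\le\|r\|+3|\alpha|$.

*Proof.* Represent $h$ by $\Phi,\psi$ with $\Phi(0)=0$. If $x(z)\ne0$, set
$$\Phi_z(s)=\sqrt{|x(z)|}\;\Phi\big((s+D_z)/x(z)\big),\qquad \psi_z=\sqrt{|x(z)|}\;\psi .$$
If $x(z)=0$, set $\Phi_z(s)=\Phi(s+D_z)$ and $\psi_z=0$. In both cases $\Phi_z$ is an embedding, and $\hat h(s+D_z,x(z))$ equals $|\Phi_z(s)-\psi_z|^2$ plus a constant.

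The direct sums $\bigoplus_z\Phi_z$ and $\bigoplus_z\psi_z$ therefore represent $g$. Since $|\Phi_z(0)|^2=\|D_z\|$, the radius is at most $\sqrt{\|D\|}+B\sqrt{\|x\|}\le B+2$.

By (4) and Cauchy–Schwarz,
$$|g(0)|\le\|D\|+|h(0)|\,\|x\|+2B\sum_z\sqrt{|x(z)|\,\|D_z\|}\le2+|h(0)|+3B.$$
Identity (6) follows from homogeneity, and the last bound follows from the triangle inequality. ∎

## 4. The core estimator

Let $A\in\mathbb R^{[n]^k}$ and $X=x_1\otimes\cdots\otimes x_k$, with every $\|x_l\|\le1$. Write $x_{\le l}$ for the product of the first $l$ factors and $x_{>l}$ for the product of the rest. Empty products equal $1$. Write $A^{(l)}$ for $A$ viewed as an $[n]^l\times[n]^{k-l}$ matrix.

The estimator also uses auxiliary vectors $p_l\in\mathbb R^{[n]^l}$ and $q_l\in\mathbb R^{[n]^{k-l}}$ for $1\le l<k$, called *guides*. In Theorem 1 they will be marginals of $P$. For $\sigma>0$, call the input *$\sigma$-guided* if
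$$\|A-X\|\le\sigma,\qquad \|p_l-x_{\le l}\|\le\sigma,\qquad \|q_l-x_{>l}\|\le\sigma,\qquad \|p_l\|\le2\qquad(1\le l<k).$$

**Proposition 6.** For $\gamma\in(0,1)$ there are random linear maps, applied separately to $A$ and to each $x_l,p_l,q_l$, with $(k/\gamma)^{O(1)}\tilde O(\log^2n)$ outputs in total. The maps do not depend on $\sigma$. If the input is $\sigma$-guided, then a polynomial-time decoder, given $\sigma$ and the outputs, returns $\|A-X\|\pm\gamma\sigma$ with probability at least $0.9$.

The rest of this section proves the proposition. We may assume that $1/\gamma$ is an integer.

### 4.1 A conserved quantity

Set $p_0=1$ and $p_k=A$, and define
$$D_l=\frac{p_l-p_{l-1}\otimes x_l}{\sigma}\quad(1\le l\le k),\qquad R_l=\frac{A^{(l)}-p_lq_l^{\top}}{\sigma}\quad(1\le l<k).$$
The triangle inequality gives $\|D_l\|\le2$ and $\|R_l\|\le4$.

The decoder will construct functions $h_l$ on $\mathbb R^{[n]^l}$, starting from $h_0(r)=|r|$. Let $g_l$ be obtained from $h_{l-1}$, $D_l$ and $x_l$ by the formula of Lemma 5. For a function $h$ on $\mathbb R^{[n]^l}$, define
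$$\operatorname{Val}_l(h)=\sum_{y\in[n]^{k-l}}\hat h\left(\frac{A^{(l)}_y-x_{>l}(y)\,p_l}{\sigma},\ x_{>l}(y)\right).$$
Then
$$\operatorname{Val}_0(h_0)=\frac{\|A-X\|}{\sigma},\qquad \operatorname{Val}_l(g_l)=\operatorname{Val}_{l-1}(h_{l-1}),\qquad \operatorname{Val}_k(g_k)=g_k(0).\tag{7}$$
The first and last identities are immediate. For the middle one, apply (6) to the term indexed by $y$. The contributions of $p_l$ cancel, leaving
$$v_z=\left(\frac{A^{(l-1)}_{(z,y)}-x_l(z)x_{>l}(y)\,p_{l-1}}{\sigma},\ x_l(z)x_{>l}(y)\right),$$
which is the argument indexed by $(z,y)$ in $\operatorname{Val}_{l-1}$.

It therefore suffices to replace each $g_l$ by a concisely described virtual distance $h_l$ with nearly the same value.

### 4.2 The sketch

Set
$$\eta=\frac{\gamma}{50k},\qquad M=\frac{72k^2}{\eta^2}+1,\qquad L=1+9k^2+3M\eta,\qquad \tau=\frac1{\lceil c_0L^2\rceil},$$
where $c_0$ is a sufficiently large absolute constant. Since $L\ge1/\eta$, we have $\tau L\le\eta/c_0$. The failure parameter $\rho$ is chosen in Section 4.4.

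Draw the following matrices independently, all with parameters $\tau,\rho$:

- a norm sketch $C_l$ on $\mathbb R^{[n]^l}$, for $0\le l\le k$;
- a summation matrix $U_l$ with columns indexed by $[n]$, for $1\le l\le k$;
- summation matrices $W_{l,1},\dots,W_{l,M}$ with columns indexed by $[n]^{k-l}$, for $1\le l<k$.

We apply Lemma 4 with $N=n^k$ and discard unneeded columns, so all summation matrices share the same $b$ and $\Lambda$.

The *record* of $r\in\mathbb R^{[n]^l}$ is the pair
$$\big(C_l\,r,\ \ C_{l-1}\,r\,U_l^\top\big),$$
where the second component treats $r$ as an $[n]^{l-1}\times[n]$ matrix. The sketch stores:

1. the record of $p_l$ and the vector $U_lx_l$, for $1\le l\le k$;
2. the record of $A^{(l)}\xi$ and the number $\langle q_l,\xi\rangle$, for every row $\xi$ of every $W_{l,i}$.

By linearity, the decoder knows the record of each $R_l\xi$. It also knows
$$C_{l-1}D_lU_l^\top=\sigma^{-1}\big(C_{l-1}p_lU_l^\top-(C_{l-1}p_{l-1})(U_lx_l)^\top\big).\tag{8}$$

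### 4.3 The decoder

A *hypothesis* at level $l$ consists of a number $c$ and a list of coefficients $\lambda_j$ and anchors $u_j\in\mathbb R^{[n]^l}\times\mathbb R$. It represents the function $h$ given by
$$\hat h(v)=\|r\|+c|\alpha|-2\sum_j\lambda_jK(v,u_j),\qquad v=(r,\alpha).\tag{9}$$
In particular, $h(0)=c$. Call the hypothesis *tame* if
$$|c|\le9k^2,\qquad \sum_j|\lambda_j|\le M\eta/8,\qquad \|u_j\|\le9\ \text{ for all } j.$$
For a tame hypothesis, $\hat h$ is $L$-Lipschitz.

*Evaluating a hypothesis.* Say that $(r,\alpha)$ is *available* if the decoder knows $C_lr$ and $\alpha$. All anchors will be available. For an available $v$, let $\tilde h(v)$ be (9) with every norm replaced by its estimate from $C_l$. If these estimates have relative error at most $\tau$ and $h$ is tame, then
$$|\tilde h(v)-\hat h(v)|\le\tau L\|v\|.\tag{10}$$

*Evaluating $g_l$.* Let $v=(r,\alpha)$, where $\alpha$ and the record of $r$ are known. With $v_z$ as in (6), the points
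$$w_j=\sum_zU_l(j,z)\,v_z\qquad(1\le j\le b)\tag{11}$$
are available at level $l-1$, by (8). Let $\tilde g_l(v)$ be the estimator in (1), with $f_j=\tilde h_{l-1}(w_j)$ and with $\mu_j$ the estimated norm of $w_j$. Round the result to a multiple of $\tau$.

*The algorithm.* Let $h_0$ have $c=0$ and an empty list. For $l=1,\dots,k$, compute $c=\tilde g_l(0,1)$. If $l=k$, return $\sigma c$. Otherwise, start with the hypothesis $h$ that has this $c$ and an empty list, and perform the following for rounds $i=1,\dots,M$.

1. Form the vectors $r=R_l\xi/\Lambda$, where $\xi$ ranges over the rows of $W_{l,i}$. *Keep* those with estimated norm at most $5$, and also keep $r=0$. The *tests* of this round are the points
$$(\theta r+\beta p_l,\ \alpha),\qquad r\text{ kept},\quad \theta,\beta,\alpha\in\tau\mathbb Z\cap[-1,1].$$
2. If $|\tilde h(v)-\tilde g_l(v)|\le5\eta$ for every test $v$, set $h_l=h$ and go to the next level.
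3. Otherwise, take the first violating test $v$. Append it as an anchor, with coefficient $\frac\eta8\operatorname{sign}(\tilde h(v)-\tilde g_l(v))$.
4. Let $Z$ be the estimate of $\sum_{j,j'}\lambda_j\lambda_{j'}K(u_j,u_{j'})$ obtained from $C_l$. Let $\nu$ be $\sqrt{\max(Z,0)}+\frac14$, rounded up to a multiple of $\frac12$. Multiply all coefficients by $\min(1,3l/\nu)$.

If all $M$ rounds make an update, set $h_l=h$. We will see that this does not happen on the good event below.

### 4.4 The good event

For $1\le l<k$, let $T_l$ be the set of all tests of all $M$ rounds at level $l$, with the norm filter of step 1 omitted. It contains $(0,1)$, and its only randomness comes from the matrices $W_{l,i}$. Put $T_0=\emptyset$ and $T_k=\{(0,1)\}$. For $l<k$, let $T_l^+$ consist of $T_l$ and all points (11) that arise from some $v\in T_{l+1}$.

For each executed round at level $l$, let $h$ be the hypothesis at the start of the round, and define
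$$e=\hat h-\hat g_l,\qquad F(r)=\sup_{\alpha,\beta\in\mathbb R}\Big(|e(r+\beta p_l,\alpha)|-8\eta(|\alpha|+|\beta|)\Big).\tag{12}$$
The *good event* is that all the following requirements hold.

- **(G1)** For all $l<k$ and $(r,\alpha),(r',\alpha')\in T_l^+$, the sketch $C_l$ estimates $\|r\|$ and $\|\alpha'r-\alpha r'\|$ within a factor $1\pm\tau$.
- **(G2)** For all $l\ge1$ and $v\in T_l$, the conclusion of Lemma 4 holds for the matrix $U_l$, the vectors $v_z$, and the function $\hat h_{l-1}$ with constant $L$.
- **(G3)** For each executed round $i$ at each level $l$, the conclusion of Lemma 4 holds for the matrix $W_{l,i}$ and the columns of $R_l$. It holds both for $\|\cdot\|$ with constant $1$ and for the function $F$ of (12) with constant $4L$.

A requirement in (G2) or (G3) is void if the hypotheses of Lemma 4 fail.

In each requirement, the matrix is independent of the vectors and the function to which it is applied:

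- The sets $T_l^+$ do not depend on any norm sketch.
- The function $h_{l-1}$ and the set $T_l$ do not depend on $U_l$.
- The function $g_l$ and the hypothesis at the start of round $i$ do not depend on $W_{l,i}$.

So each requirement fails with probability at most $\rho$. There are $(kb/\gamma)^{O(1)}$ requirements, and $b=(k/\gamma)^{O(1)}\log n\log(1/\rho)$. Taking $\rho$ to be a sufficiently large constant power of $\gamma/(k\log_2 n)$ gives the good event probability at least $0.9$.

### 4.5 Analysis on the good event

We prove the following by induction on $l<k$.

> The hypothesis $h_l$ is tame, is a virtual distance of radius $3l$, and satisfies $|h_l(0)|\le9kl$. For $l\ge1$,
> $$|\operatorname{Val}_l(h_l)-\operatorname{Val}_l(g_l)|\le50\eta.\tag{13}$$

This holds for $l=0$. Assume it for $l-1$, and write $g=g_l$.

**The labels are accurate.** By Lemma 5, $g$ is a virtual distance of radius $3l-1$, and $|g(0)|\le9kl-1$. By (6), $\hat g$ is $3L$-Lipschitz.

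By (G1), step 1 keeps every sampled vector of norm at most $4$, and every kept vector has norm at most $6$. So every test $v=(r,\alpha)$ has $\|r\|\le8$ and $|\alpha|\le1$. It follows that $\|v\|\le9$ and $\sum_z\|v_z\|\le11$. Now (G1), (G2) and (10) give
$$|\tilde g_l(v)-\hat g(v)|=O(\tau L)\le\eta.\tag{14}$$
In particular, $|c-g(0)|\le\eta$, and so $|c|\le9kl$. The bound $|c-g(0)|\le\eta$ also holds when $l=k$, by the same argument.

Each round adds at most $\eta/8$ to $\sum_j|\lambda_j|$, so all hypotheses at this level are tame. By (10), every test also satisfies
$$|\tilde h(v)-\hat h(v)|\le\eta.\tag{15}$$

**The learner stops.** Represent $g$ by $\Phi,\psi$ with $\Phi(0)=0$ and $|\psi|\le3l-1$. Associate with the current hypothesis the vector $\varphi=\sum_j\lambda_j\Psi(u_j)$. By (5) and (9),
$$h(r)=|\Phi(r)-\varphi|^2+c-|\varphi|^2,$$
so $h$ is a virtual distance of radius $|\varphi|$. By (4),
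$$\hat h(v)-\hat g(v)=2\langle\Psi(v),\psi-\varphi\rangle+(c-g(0))|\alpha|.$$

Suppose step 3 selects a test $v$ with sign $s$. By (14) and (15), $s(\hat h(v)-\hat g(v))>3\eta$, and hence $s\langle\Psi(v),\psi-\varphi\rangle\ge\eta$. Also $|\Psi(v)|^2\le8$. Adding $s\frac\eta8\Psi(v)$ to $\varphi$ therefore decreases $|\psi-\varphi|^2$ by at least
$$\frac{\eta^2}4-\frac{\eta^2}8=\frac{\eta^2}8 .$$

In step 4,
$$\big|Z-|\varphi|^2\big|\le81\tau(M\eta/8)^2\le\tau L^2\le\tfrac1{16},$$
so $|\varphi|\le\nu\le|\varphi|+1$. If $\nu\le3l$, then $\varphi$ is unchanged and has norm at most $3l$. If $\nu>3l$, then $\varphi$ is shrunk radially to a norm in $[3l-1,3l]$. This is the nearest-point projection onto a centered ball that contains $\psi$, so it does not increase $|\psi-\varphi|$.

Initially $|\psi-\varphi|^2\le9k^2$. There are therefore at most $72k^2/\eta^2<M$ updates, and some round stops at step 2. The resulting $h_l$ has radius $3l$.

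**Stopping preserves the value.** Consider the stopping round, with $e$ and $F$ as in (12). The function $e$ is positively homogeneous and $4L$-Lipschitz. By (14) and (15), $|e|\le7\eta$ on every test. Rounding $\theta,\beta,\alpha$ to the grid moves the point $(\theta r+\beta p_l,\alpha)$ by at most $9\tau$. So, for every kept $r$,
$$|e(\theta r+\beta p_l,\alpha)|\le7\eta+36L\tau\le8\eta\qquad\text{for all }\theta,\beta,\alpha\in[-1,1].\tag{16}$$

Taking $r=0$ and using homogeneity gives $|e(\beta p_l,\alpha)|\le8\eta\max(|\alpha|,|\beta|)$ for all real $\alpha,\beta$. Thus $F(0)=0$. As a supremum of $4L$-Lipschitz functions, $F$ is then finite and $4L$-Lipschitz. It is also positively homogeneous, so (G3) applies to it.

For a kept $r$, homogeneity and (16) give
$$|e(r+\beta p_l,\alpha)|\le8\eta\max(1,|\alpha|,|\beta|)$$
for all real $\alpha,\beta$. Hence $F(r)\le8\eta$.

Let $w=R_l\xi$ for a row $\xi$ of this round's matrix, and suppose $\omega(\|w\|/\Lambda)\ne0$. Then $1\le\|w/\Lambda\|\le4$, so $w/\Lambda$ was kept, and
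$$F(w)\le8\eta\Lambda\le8\eta\|w\|.$$
Write $R_{l,y}$ for column $y$ of $R_l$. Applying (G3) with exact values, first to $F$ and then to the norm, gives
$$\sum_yF(R_{l,y})\le8\eta\big(\|R_l\|+O(\tau)\big)+O(\tau L)\le34\eta.$$

The argument indexed by $y$ in $\operatorname{Val}_l$ is $(R_{l,y}+\beta_yp_l,\ \alpha_y)$, where
$$\alpha_y=x_{>l}(y),\qquad \beta_y=\frac{q_l(y)-x_{>l}(y)}{\sigma}.$$
We have $\sum_y|\alpha_y|\le1$ and $\sum_y|\beta_y|\le1$. The decoder does not know these coefficients, but the supremum in (12) covers all their possible values. Therefore
$$|\operatorname{Val}_l(h_l)-\operatorname{Val}_l(g_l)|\le\sum_y\Big(F(R_{l,y})+8\eta(|\alpha_y|+|\beta_y|)\Big)\le50\eta.$$
This proves (13) and completes the induction.

By (7), (13) and the bound $|c-g_k(0)|\le\eta$, the output differs from $\|A-X\|$ by at most $50k\eta\sigma=\gamma\sigma$.

**Resources.** There are $O(kMb)$ records, each consisting of $O(b\tau^{-2}\log(1/\rho))$ numbers. This totals $(k/\gamma)^{O(1)}\tilde O(\log^2n)$ numbers, and the same bound covers the seed length in bits. Each coefficient of the linear maps is a product of at most three matrix entries, so it has $O(\log(n^k/\gamma))$ bits and is efficiently computable.

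The decoder examines polynomially many tests. It can generate them one at a time and store anchors by their indices. Its arithmetic is rational, since $\nu$ can be found by comparing squares. The coefficients $\lambda_j$ need $(k/\gamma)^{O(1)}$ bits, and $c$ is rounded at every level, so precision does not accumulate across levels. This proves Proposition 6. ∎

## 5. Relative error and the proof of Theorem 1

The sketch does not depend on $\sigma$, so the decoder can search for the right scale.

**Lemma 7.** Let $\kappa\ge1$ and $\gamma=\varepsilon/(8\kappa)$, and suppose $d\in\{0\}\cup[d_{\min},d_{\max}]$. Suppose that at each scale $\sigma\ge\kappa d$ we can obtain an estimate $d\pm\gamma\sigma$. Then we can compute $(1\pm\varepsilon)d$ by querying scales from a fixed list of length $O(1+\log(d_{\max}/d_{\min}))$.

*Proof.* Start at $\sigma=\kappa d_{\max}$. If the estimate exceeds $\sigma/(4\kappa)$, return it. Otherwise halve $\sigma$ and repeat. Return $0$ once $\sigma<\kappa d_{\min}$.

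Whenever we halve, $d\le3\sigma/(8\kappa)$, so the condition $\sigma\ge\kappa d$ is maintained. In particular, returning $0$ is correct. Whenever we return an estimate, $d\ge\sigma/(8\kappa)$, so its error is at most $\gamma\sigma\le\varepsilon d$. ∎

**Proof of Theorem 1.** Take $A=P$ and $x_l=P_l$, so that $d=\|A-X\|=2\Delta$. Let $p_l$ be the marginal of $P$ on the first $l$ coordinates, and let $q_l$ be its marginal on the remaining coordinates. The corresponding marginals of $X$ are $x_{\le l}$ and $x_{>l}$. Marginalization does not increase $\ell_1$ distance, so the input is $\sigma$-guided for every positive $\sigma\ge d$.

Let $m_0\le m$ be the final number of tuples, which we count exactly. We maintain the sketch of Proposition 6 on the unnormalized frequency vectors and divide by $m_0$ at the end. An update changes one entry of each of these vectors by $\pm1$. The sketch can therefore be maintained in one pass, with $O(\log(n^km/\varepsilon))$ bits per counter.

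Every entry of $A-X$ is a multiple of $m_0^{-k}$, so $d\in\{0\}\cup[m^{-k},2]$. Apply Lemma 7 with $\kappa=1$. There are $O(k\log m)$ scales. Taking the median over $O(\log(k\log m)+\log(1/\delta))$ independent sketches makes the estimates correct at all listed scales $\sigma\ge d$, with probability at least $1-\delta$.

Multiplying the number of copies, the number of counters and the counter length gives the stated space bound. The decoder works with rationals of $(k/\varepsilon)^{O(1)}\log(nm)$ bits and fits within the same bound. ∎

## 6. Proof of Theorem 2

Marginals of a signed tensor can cancel, so we use random contractions as guides. It suffices to achieve success probability $0.9$ and then take a median of independent repetitions.

**Normalization.** Use independent norm sketches to estimate every $\|x_l\|$ within $1\pm1/(8k)$ and $\|A\|$ within $1\pm\varepsilon$, with total failure probability at most $0.01$. If some $x_l=0$, return the estimate of $\|A\|$.

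Otherwise, divide each $x_l$ by a known scalar so that $1-1/(2k)\le\|x_l\|\le1$, and divide $A$ by the product of these scalars. By linearity this can be done after sketching, and the answer is scaled back at the end. All the vectors $x_{\le l}$ and $x_{>l}$ now have norm in $[1/2,1]$. Put $E=A-X$ and $d=\|E\|$. By integrality of the original input,
$$d\in\{0\}\cup\big[(2nm)^{-k},\ n^km+1\big].$$

**Random contractions.** For $1\le l<k$, draw independent vectors
$$\chi_l\in\mathbb R^{[n]^l},\qquad \zeta_l\in\mathbb R^n,\qquad \pi_l\in\mathbb R^{[n]^{k-l}}$$
from Fact 3, with accuracy $1/(1000k)$. Set $\chi_0=1$ and $s_0=1$, and define
$$s_l=\langle\chi_l,x_{\le l}\rangle,\qquad u_l=\langle\zeta_l,x_l\rangle,\qquad t_l=\langle\pi_l,x_{>l}\rangle.$$

By Fact 3, Markov's inequality and a union bound, there is a number $H=(k\log n)^{O(1)}$, with $H\ge1$, such that the following hold for all $l$ with probability at least $0.99$:

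- Each of $|s_l|,|u_l|,|t_l|$ is at least $1/H$.
- Each of $\|E^{(l)}\pi_l\|$, $\|\chi_l^\top E^{(l)}\|$, $|\langle E,\chi_l\otimes\pi_l\rangle|$ and $|\langle E,\chi_{l-1}\otimes\zeta_l\otimes\pi_l\rangle|$ is at most $Hd$.

Condition on this event. The sketch stores $u_l$ and the two numbers
$$a_l=\langle A,\chi_l\otimes\pi_l\rangle=s_lt_l\,(1\pm H^4d),$$
$$a_l'=\langle A,\chi_{l-1}\otimes\zeta_l\otimes\pi_l\rangle=s_{l-1}u_lt_l\,(1\pm H^4d).$$

**Guides.** Let $\kappa=c_1kH^4$ for a sufficiently large absolute constant $c_1$. We exhibit guides for every scale $\sigma\ge\kappa d$.

If $\sigma\ge1$, take $p_l=0$ and $q_l=0$.

If $\sigma<1$, then $kH^4d\le1/c_1$. The decoder computes
$$\tilde s_0=1,\qquad \tilde t_l=\frac{a_l'}{\tilde s_{l-1}u_l},\qquad \tilde s_l=\frac{a_l}{\tilde t_l}.$$
By induction, each ratio $t_l/\tilde t_l$ and $s_l/\tilde s_l$ is a product of at most $2k$ factors of the form $(1\pm H^4d)^{\pm1}$. Each ratio therefore equals $1\pm O(kH^4d)$. Take
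$$p_l=\frac{A^{(l)}\pi_l}{\tilde t_l}=\frac{t_l}{\tilde t_l}\Big(x_{\le l}+\frac{E^{(l)}\pi_l}{t_l}\Big),$$
$$q_l=\frac{(A^{(l)})^\top\chi_l}{\tilde s_l}=\frac{s_l}{\tilde s_l}\Big(x_{>l}+\frac{(E^{(l)})^\top\chi_l}{s_l}\Big).$$
Then $\|p_l-x_{\le l}\|$ and $\|q_l-x_{>l}\|$ are $O(kH^4d)$, hence at most $\kappa d\le\sigma$. In particular, $\|p_l\|\le2$. In both cases the input is $\sigma$-guided.

**Conclusion.** The measurements of $A^{(l)}\pi_l$ and $(A^{(l)})^\top\chi_l$ required by Proposition 6 are linear in $A$, with efficiently computable coefficients. We store them, and divide by $\tilde t_l$ and $\tilde s_l$ during decoding.

Apply Proposition 6 with fresh randomness and $\gamma=\varepsilon/(8\kappa)$. Amplify by medians so that it succeeds at all of the $O(k\log(nm))$ relevant scales with probability at least $0.99$, and then apply Lemma 7. Since $\kappa=(k\log n)^{O(1)}$, all resources are polynomial as claimed. ∎
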